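\documentclass{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}\newcommand{\CC}{\mathcal C}
\newcommand{\Sq}{\mathcal S}\newcommand{\LL}{\mathcal L}\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}\newcommand{\ZZ}{\mathcal Z}
\newcommand{\E}{\mathbb E}\newcommand{\Pb}{\mathbb P}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\bp}{\mathbf p}\newcommand{\bu}{\mathbf u}\newcommand{\br}{\mathbf r}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1}:}

\begin{document}

\title[Sharp bounds for decompositions of sums of squares]{Gaussian primes in product sets and sharp bounds\\ for additive decompositions of sums of squares}
\author{Claude}
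\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that the set of sums of two squares equals $\A_1+\A_2$, where both summands have at least two elements. Elsholtz and Stadlmann determined the counting functions of the summands up to powers of $\log x$. We show that each lies between $(\frac45-o(1))\sqrt x$ and $\sqrt x+O(1)$, and that their sum is at least $(\frac{113}{65}-o(1))\sqrt x$. All three constants are optimal. The main new tool is an asymptotic formula for Gaussian primes whose real and imaginary parts lie in two arbitrary dense sets.
\end{abstract}

\maketitle

\section{Introduction}

We find the optimal bounds for the sizes of the summands in an additive decomposition of the sums of two squares. The constants come from a count of Gaussian primes in Cartesian products.

The subject goes back to Ostmann, who asked whether the primes agree, up to finitely many elements, with a non-trivial sumset. Elsholtz and Harper \cite{EH} showed that both summands would have $O(\sqrt x\log\log x)$ elements up to $x$. Green and Harper \cite{GH} reduced the question to an inverse conjecture for the large sieve, and a recent preprint of OpenAI \cite{OA} answers it in the negative.

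\subsection{Decompositions of sums of squares}
Let $\Sq=\{0,1,4,\dots\}$. A \emph{decomposition} is a pair $\A_1,\A_2\subseteq\Z$ with $|\A_1|,|\A_2|\ge2$ and $\A_1+\A_2=\Sq+\Sq$. Elsholtz and Stadlmann \cite[Theorem 1]{ES} proved that every decomposition satisfies
\begin{equation}\label{ES}
\sqrt x\,(\log x)^{-9/2}\ll|\A_i\cap[1,x]|\ll\sqrt x\,(\log x)^4
\end{equation}
for large $x$. They also built decompositions by deleting up to a fifth of the squares, and pointed out the gap between these examples and \eqref{ES}. We close this gap, including the constants.

\begin{thm}\label{main}
Every decomposition satisfies, as $x\to\infty$,
\begin{gather*}
(\tfrac45-o(1))\sqrt x\le|\A_i\cap[1,x]|\le\sqrt x+O(1)\qquad(i=1,2),\\
|\A_1\cap[1,x]|+|\A_2\cap[1,x]|\ge(\tfrac{113}{65}-o(1))\sqrt x .
\end{gather*}
The constants $\frac45$, $1$ and $\frac{113}{65}$ are best possible.
\end{thm}

After division by $\sqrt x$, these inequalities describe a pentagon, and each of its vertices is attained by a decomposition. So Theorem~\ref{main} implies every valid linear inequality between the two normalised counting functions. It also gives the optimal lower bound $(\frac{244}{325}-o(1))x$ for the product of the counting functions. We deduce it from a more precise statement.

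\begin{thm}\label{structure}
Translate a decomposition so that $\min\A_1=\min\A_2=0$. Then $\A_1,\A_2\subseteq\Sq$, and the sets $\ZZ_i=\{1\le u\le X:u^2\notin\A_i\}$ satisfy, as $X\to\infty$,
\[
|\ZZ_i|+2|\ZZ_i\setminus5\Z|\le(\tfrac15+o(1))X,\qquad
|\ZZ_1\cup\ZZ_2|\le(\tfrac{17}{65}+o(1))X,\qquad|\ZZ_1\cap\ZZ_2|=o(X).
\]
\end{thm}

Thus a summand attains the constant $\frac45$ only if, apart from $o(X)$ exceptions, it omits exactly the squares of the multiples of $5$. Like \cite{ES}, we treat exact decompositions. We obtain no rate for the terms $o(1)$.

\subsection{Gaussian primes in product sets}
Put $\Lambda(z)=\frac\pi4\log|z|^2$ if $z\in\Z[i]$ is prime, and $\Lambda(z)=0$ otherwise. Let $\nu_y$ be the indicator function of the Gaussian integers coprime to all rational primes $p\le y$, multiplied by the constant $c_y\asymp\log y$ that gives it mean $1$.

\begin{thm}\label{gauss}
Let $\gamma\in\{1,1+i\}$ and $Q=\exp((\log X)^{1/10})$. Uniformly for $f,g:\Z\to[-1,1]$ supported on $[-X,X]$,
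\[
\sum_{z\in\Z[i]}(\Lambda(z)-\nu_Q(z))\,f(\Re\gamma z)\,g(\Im\gamma z)=o(X^2).
\]
\end{thm}

\subsection{Comparison with earlier work}
Fouvry and Iwaniec \cite{FI} counted Gaussian primes with one coordinate in an arbitrary set. Green and Sawhney \cite{GS} counted primes $x^2+ny^2$ with both variables prime, and we borrow their idea of controlling bilinear sums by Gowers norms through concatenation. Their argument is designed for functions whose Gowers norms save a large power of $\log X$. For arbitrary sets we have to make do with a constant saving, so we carry a sieve weight through the bilinear sums.

The proof that $\A_i\subseteq\Sq$ starts from \eqref{ES} and owes its strategy to \cite{OA}, although no result of that preprint is assumed. Section~\ref{sec:transfer} takes from it the positive statistic, the repeated use of Cauchy--Schwarz along a binary tree, and the averaging over permutations of primes. Lemma~\ref{centre} follows \cite[Section 3]{OA} closely. Our setting offers only half of the primes, and restrictions modulo $p^2$. Section~\ref{sec:residues} deals with this, partly by a differencing argument of Green and Harper \cite{GH}. We also freeze new primes at each level of the tree, which avoids the separate treatment of higher order characters in \cite{OA}.

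\subsection{Structure of the paper}
Section~\ref{sec:gauss} proves Theorem~\ref{gauss}. Sections~\ref{sec:residues} and~\ref{sec:transfer} show that the summands resemble translates of the quadratic residues or non-residues modulo most primes $p\equiv3\bmod4$. Section~\ref{sec:squares} deduces that they consist of squares. Section~\ref{sec:sharp} finds the constants and gives the extremal constructions.

\subsection{Notation}
We write $e(x)=e^{2\pi ix}$, $\LL=\log N$ and $\CC(N)=\CC\cap[0,N]$, where $N$ is always large. The Jacobi symbol modulo $q$ is $\chi_q$, and $\mu$ is the M\"obius function. The set of primes $p\equiv3\bmod 4$ is $\PP$, and $p\sim Y$ means $p\in\PP\cap(Y,2Y]$. Averages $\E$ and probabilities $\Pb$ are uniform unless stated otherwise. Norms, inner products and Fourier coefficients on finite groups use probability measure. For a real function $f$ supported on $[-X,X]$, the Gowers norm is given by
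\[
\|f\|_{U^k}^{2^k}=X^{-k-1}\sum_{n\in\Z,\,h\in\Z^k}\ \prod_{\omega\in\{0,1\}^k}f(n+\omega\cdot h).
\]
We fix an even Schwartz function $\beta\ge0$ with $\beta\ge1$ on $[0,1]$ and $\widehat\beta$ supported on $[-1,1]$.

\subsection{Standard results}
We freely use the large sieve and its dual, upper bound sieves, the fundamental lemma, Weil's bound, the Siegel--Walfisz theorem in $\Z$ and $\Z[i]$, and Hecke's theorem on Gaussian primes in sectors. We record three further results.

\begin{lemma}[Weyl, Vinogradov; see {\cite[Sections 3, 4]{GT}}]\label{weyl}
Let $0<\delta<\frac12$.
\begin{enumerate}
\item If $|\sum_{v\le V}e(\alpha v^2)|\ge\delta V$, then $\|q\alpha\|\le\delta^{-O(1)}V^{-2}$ for some $1\le q\le\delta^{-O(1)}$.
\item If $\|v\alpha\|\le\eps\le\delta/4$ for at least $\delta V$ integers $v\in[1,V]$, then $\|q\alpha\|\le\delta^{-O(1)}\eps/V$ for some $1\le q\le\delta^{-O(1)}$.
\end{enumerate}
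\end{lemma}

\begin{lemma}[Kai {\cite[Theorem 2.2]{Kai}}]\label{kai}
Fix $k$ and a norm on $\mathbb C=\mathbb R^2$, and let $Q$ be as in Theorem~\ref{gauss}. The normalised $U^k$ norm of $\Lambda-\nu_Q$ on the Gaussian integers in the ball of radius $X$ tends to zero as $X\to\infty$.
\end{lemma}

Kai's function also counts prime powers, whose contribution is negligible. Next, for $f:\Z/N\Z\to[-1,1]$ and finite multisets $P_1,\dots,P_r$, define the box norm by
\[
\|f\|_{P_1,\dots,P_r}^{2^r}=\E_n\,\E_{h_j^0,h_j^1\in P_j}\prod_{\omega\in\{0,1\}^r}f(n+h_1^{\omega_1}+\dots+h_r^{\omega_r}).
\]
For a progression $P=\{td:|t|\le T\}$ put $\eps P=\{td:|t|\le\eps T\}$. Progressions and sumsets are counted with multiplicity.

\begin{lemma}[Tao--Ziegler]\label{concat}
Let $\delta>0$ and let $l$ be a power of $2$. There is $\eps=\eps(\delta,l)>0$ such that, for every such $f$ and every finite family of progressions $P_{i,j}$,
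\[
\E_i\|f\|_{P_{i,1},P_{i,2},P_{i,3}}\ge\delta\quad\Longrightarrow\quad
\E_{i_1,\dots,i_l}\|f\|_{(\eps P_{i_1,j_1}+\dots+\eps P_{i_l,j_l})_{j\in\{1,2,3\}^l}}\ge\eps .
\]
\end{lemma}
This is the Bessel inequality for box norms \cite[Theorem 1.24]{TZ}, applied $\log_2l$ times.

\section{Gaussian primes in product sets}\label{sec:gauss}

Throughout this section $F(z)=f(\Re\gamma z)g(\Im\gamma z)$. We first show that the sum in Theorem~\ref{gauss} is small when $f$ or $g$ has small Gowers norm. The structured parts of $f$ and $g$ are then handled by Lemma~\ref{kai}.

\subsection{Removing a sieve weight}
For $w<y$ write $W=\prod_{p\le w}p$ and $\nu_y=\nu_w\nu_{w,y}$, where $\nu_{w,y}$ is the analogous weight for the primes in $(w,y]$.

\begin{lemma}\label{rough}
Let $w\ge100$ and $0<\eta<\frac1{100}$. Let $X$ be large in terms of $w,\eta$, and let $w<y\le X^{\eta^2}$. Let $r\le4$, and let $v_1,\dots,v_r\in\Z[i]$ be coprime to the odd primes up to $y$, with $|v_j|\le2MX^{-2\eta}$. Suppose that $F_j:\Z[i]\to[-1,1]$ satisfies $F_j(m+v_j)=F_j(m)$ and that $\prod_jF_j$ is supported on $|m|\le M$. Then for every $c\in\Z[i]$,
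\[
\sum_{m\equiv c\bmod W}(\nu_{w,y}(m)-1)\prod_jF_j(m)\ll\frac{M^2}{W^2}\big(w^{-1}+e^{-1/(4\eta)}\big)^{1/16}.
\]
\end{lemma}

\begin{proof}
Replace $m$ by $m+W\sum_jt_jv_j$ and average over $1\le t_j\le X^\eta$. As $F_j$ does not depend on $t_j$, $r$ applications of Cauchy--Schwarz bound the sum by $O(M^2W^{-2}E^{1/2^r})$, where
\[
E=\E_{m,t^0,t^1}\prod_{\omega\in\{0,1\}^r}(\nu_{w,y}(L_\omega)-1),\qquad L_\omega=m+W\sum_jt_j^{\omega_j}v_j,
\]
and $m\equiv c\bmod W$ ranges over a square of side $4M$.

Let $w<p\le y$. Each $L_\omega$ is uniformly distributed modulo $p$, and two distinct forms are both non-units with probability $O(p^{-2})$. This is clear for inert $p$. If $p=\mathfrak p\bar{\mathfrak p}$, conditions at $\mathfrak p$ and $\bar{\mathfrak p}$ are independent because of $m$. For two conditions at $\mathfrak p$, note that $L_\omega-L_{\omega'}$ does not involve $m$ and is divisible by $\mathfrak p$ with probability $1/p$.

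By the fundamental lemma, with level $X^{\eta/4}$, any product of some of the $\nu_{w,y}(L_\omega)$ therefore has mean $(1+O(e^{-1/(4\eta)}))\prod_{p>w}(1+O(p^{-2}))$. On expanding $E$ the main terms cancel.
\end{proof}

\subsection{Functions with small Gowers norm}

\begin{prop}\label{uniform}
For every $\delta>0$ there are $k\ge2$ and $\eps>0$ such that, for large $X$, the inequality $|\sum_z(\Lambda-\nu_Q)(z)F(z)|\ge\delta X^2$ implies $\|f\|_{U^k}\ge\eps$ and $\|g\|_{U^k}\ge\eps$.
\end{prop}

\begin{proof}
By the symmetry $z\mapsto iz$ it suffices to treat $f$. Let $\eta$ be a small multiple of $\delta$, and put $y=X^{\eta^2}$ and $w=\eta^{-200}$.

\step1 Reduction to bilinear sums. Let $Z$ run over the numbers $2^j\sqrt y\le X^{1/2-\eta}$ with $j\ge0$. Let $\varpi$ run over the split Gaussian primes in the first quadrant with $Z<|\varpi|\le2Z$. Among the composite $z$ with $|z|\le2X$ and $\nu_y(z)\ne0$ we discard three classes.
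\begin{itemize}
\item Those with an inert prime factor. There are $O(X^2/y)$ of them.
\item Those whose prime factors all exceed $X^{1/2-\eta}$ in modulus. They are products of two primes, and there are $O(\eta X^2/\log X)$ of them.
\item Those with two prime factors in one range $(Z,2Z]$. By an upper bound sieve there are $\ll\sum_ZX^2(\log Z)^{-2}(\log y)^{-1}=o(X^2/\log X)$ of them.
\end{itemize}
Extracting the smallest prime factor from the others gives
\[
\sum_{z\text{ prime}}F(z)=\frac1{c_y}\sum_z\nu_y(z)F(z)-\sum_Z\sum_\varpi\sum_m\alpha_Z(m)F(\varpi m)+O\Big(\frac{\eta X^2}{\log X}\Big).
\]
Here $\alpha_Z$ is the indicator function of the non-units in the support of $\nu_y$ with no prime factor of modulus at most $2Z$. Put $M=2X/Z$. As $\sum_Z1/\log Z\ll1/\eta$,
\[
X^{-2}\Big|\sum\Lambda F\Big|\ll\eta+\eta^{-2}X^{-2}\Big|\sum\nu_yF\Big|+\eta^{-3}\max_Z\Sigma_Z,\qquad
\Sigma_Z=M^{-2}\sum_m\nu_y(m)|\E_\varpi F(\varpi m)|.
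\]

\step2 Removing the weights. The functions $m\mapsto f(\Re am)$ and $m\mapsto g(\Im am)$ have periods $i\bar a$ and $\bar a$. By Lemma~\ref{rough}, both $\sum\nu_yF$ and $\sum\nu_QF$ equal $\sum\nu_wF+O(\eta^{12}X^2)$. By Cauchy--Schwarz and Lemma~\ref{rough} with $r=4$,
\[
\Sigma_Z^2\ll\eta^{12}+\Sigma_Z',\qquad\Sigma'_Z=\E_{\varpi,\varpi'}M^{-2}\Big|\sum_m\nu_w(m)F(\varpi m)F(\varpi'm)\Big|.
\]
From now on constants may depend on $\eta$. Either $|\sum\nu_wF|\gg X^2$, or $\Sigma'_Z\gg1$ for some $Z$. In the first case the sum of $f$ over some class modulo $2W$ has modulus $\gg X$, so $\|f\|_{U^k}\gg_k1$ for all $k\ge2$. We may assume the second case.

\step3 A box norm. Put $a=\gamma\varpi$, $a'=\gamma\varpi'$ and $T=X/Z^2\ge X^{2\eta}$. Shift $m$ by $W(t_1\bar a+t_2\bar a'+t_3i\bar a')$ with $|t_j|\le T$. This fixes $\nu_w$, and each factor other than $f(\Re am)$ is independent of one of the $t_j$. The argument $\Re am$ moves by $W\sum_jt_jd_j$, where
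\[
d_1=|a|^2,\qquad d_2=\Re(a\bar a'),\qquad d_3=\Re(ia\bar a').
\]
The coordinates of $a$ are coprime, so $\Re am$ takes each value on a proportion $O(1/X)$ of the $m$ with $|m|\ll M$. Three applications of Cauchy--Schwarz give
\[
\E_{\varpi,\varpi'}\|f\|_{P_1,P_2,P_3}\gg1,\qquad P_j=\{tWd_j:|t|\le T\}.
\]
Here we work in a cyclic group of order $\asymp X$, large enough to exclude wrap-around.

Each random variable $d=d_j$ satisfies $|d|\le8Z^2$ and
\begin{equation}\label{dlaw}
\Pb(d=n)\ll Z^{-2}\log Z,\qquad\Pb(q\mid d)\ll q^{-2/3}\ \ (q\le8Z^2),\qquad\Pb(|d|\le\tau Z^2)\ll\tau+o(1).
\end{equation}
The first bound holds because $d_1$ determines $\varpi$ up to $O(1)$ choices, while $\varpi$ and one of $d_2,d_3$ determine $\varpi'$ up to $O(1)$ choices. It implies the second bound for $q>(\log Z)^3$. For smaller $q$ we use Siegel--Walfisz: given $\varpi$, the condition $q\mid d_2$ or $q\mid d_3$ confines $\varpi'$ to $O(q)$ classes modulo $q$, while $q\mid d_1$ forces $q\le2$. The third bound follows from Hecke's theorem.

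\step4 Concatenation. Let $c$ be a small multiple of $\eta^2$, and apply Lemma~\ref{concat} with $l\ge1/c$. Each resulting sum of progressions is built from independent variables $d^{(1)},\dots,d^{(l)}$ satisfying \eqref{dlaw}. The probability that two of its elements coincide is
\[
I=\int_0^1\prod_{j\le l}K(d^{(j)}\theta)\,d\theta,\qquad K(\theta)=|\E_{|t|\le\eps T}e(t\theta)|^2 .
\]
We claim that $XI$ is bounded in probability. The $\theta$ with $\E K(d_j\theta)\le X^{-c}$ for $j=1,2,3$ contribute at most $1/X$ to $\E I$. For any other $\theta$ we have $\|n\theta\|\le X^c/T$ for at least $Z^2X^{-2c}$ positive integers $n\le8Z^2$. By Lemma~\ref{weyl}, $\theta$ is within $X^{O(c)-1}$ of a reduced fraction with denominator $q\le X^{O(c)}$.

Let $D=\gcd(d^{(1)},d^{(2)})$. If $q\nmid D$, the integrand is $O(q^2/T^2)$, so these arcs contribute $o(1/X)$. There are at most $D$ other arcs, each contributing $O(1/(T|d^{(1)}|))$. By \eqref{dlaw}, $D$ and $Z^2/|d^{(1)}|$ are bounded in probability. This proves the claim.

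Hence for some choice of the primes, the box norm of order $k'=3^l$ is at least $\eps/2$ and all $k'$ sums of progressions have $I\ll1/X$. The difference of two random elements of such a sum takes each value with probability at most $I$. Therefore
\[
1\ll X^{-k'-1}\sum_{h\in\Z^{k'}}\Big|\sum_n\prod_\omega f(n+\omega\cdot h)\Big|\ll\|f\|_{U^{k'+1}}^{2^{k'}}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{gauss}}
We use a standard decomposition; compare \cite{TTV}. Given $\delta$, take $k,\eps$ from Proposition~\ref{uniform} and let $G=\Z/\lceil10X\rceil\Z$. On a finite abelian group, call a function \emph{dual} if it is a convex combination of functions
\[
x\mapsto\E_{h}\prod_{\omega\in\{0,1\}^k\setminus\{0\}}a_\omega(x+\omega\cdot h),\qquad-1\le a_\omega\le1.
\]
The inner product of any function with a dual function is at most its $U^k$ norm. A product of two dual functions is dual, as one sees by writing the variable of the second average as $h+h'$ and fixing $h'$.

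Start with $f_0=0$. If $f'=\frac12(f-f_j)1_{[-X,X]}$ has $\|f'\|_{U^k}\ge\eps$, then $\langle f',\phi\rangle\ge\eps'$ for a dual function $\phi$ on $G$, with $\eps'=\eps'(\eps,k)>0$. Let $f_{j+1}$ be $f_j+\eps'\phi$, truncated to $[-1,1]$. This lowers $\|(f-f_j)1_{[-X,X]}\|_2^2$ by at least $\eps'^2$, so the process stops after $O_\delta(1)$ steps.

Thus $f=\tilde f+2f'$ on $[-X,X]$, where $|\tilde f|,|f'|\le1$ and $\|f'\|_{U^k}<\eps$. By Weierstrass's theorem, $\tilde f$ is uniformly within $\delta$ of a linear combination of dual functions with coefficients of total size $O_\delta(1)$. Decompose $g$ in the same way.

The terms involving $f'$ or $g'$ contribute $O(\delta X^2)$ by Proposition~\ref{uniform}. So do the uniform errors, as $\Lambda+\nu_Q$ has bounded mean. If $\phi,\phi'$ are dual on $G$, then $\phi(\Re\gamma z)\phi'(\Im\gamma z)$ is dual on $G^2$. The remaining terms are therefore $o(X^2)$, by Lemma~\ref{kai} for the norm $\max(|\Re\gamma z|,|\Im\gamma z|)$. Since $\delta$ is arbitrary, the theorem follows.\qed

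\begin{cor}\label{pair}
Let $\delta>0$, let $w$ be large in terms of $\delta$, and let $X$ be large in terms of $w$. Let $c_1,c_2$ be odd, and suppose that no odd prime $p\le w$ divides $c_1^2+c_2^2$. If $\mathcal X_j\subseteq[1,X]\cap(c_j+W\Z)$ and $|\mathcal X_j|\ge\delta X/W$ for $j=1,2$, then $(u+iv)/(1+i)$ is a Gaussian prime for some $u\in\mathcal X_1$, $v\in\mathcal X_2$.
\end{cor}

\begin{proof}
Take $\gamma=1+i$, $f=1_{\mathcal X_1}$, $g=1_{\mathcal X_2}$. Then $F$ is supported on two classes modulo $W$, on which $\nu_w=c_w$. By Lemma~\ref{rough}, $\sum\nu_QF=c_w(|\mathcal X_1||\mathcal X_2|+O(X^2W^{-2}w^{-1/16}))\gg_wX^2$. Now apply Theorem~\ref{gauss}.
\end{proof}

\section{Residue class structure}\label{sec:residues}

In Sections~\ref{sec:residues}--\ref{sec:squares} we fix a decomposition $\A,\B$. Both sets are bounded below, so we may translate them to have minimum $0$. Implied constants may depend on $\A$ and $\B$, and we use \eqref{ES} without comment. For $p\in\PP$ put
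\[
\Omega_p=-\B\bmod p,\qquad\alpha_p=|\Omega_p|/p,\qquad f_p=\alpha_p-1_{\Omega_p}.
\]
A sum of two squares divisible by $p$ is divisible by $p^2$. Hence, as in \cite{ES},
\begin{equation}\label{lift}
\text{elements of $\A$ lying in the same class of $\Omega_p$ are congruent modulo $p^2$.}
\end{equation}

For a finite set $\CC$ let $\sigma_{\CC,p}(n)=p\,\Pb_{c\in\CC}(c\equiv n\bmod p)$. Gallagher's count \cite{Ga} of the prime factors of differences gives
\begin{equation}\label{coll}
\sum_{p\le2Y}\frac{\log p}p\|\sigma_{\CC,p}\|_2^2\ll\log N\qquad\text{if }\CC\subseteq[-N,N],\ |\CC|\ge Y.
\end{equation}
Taking $\CC=-\B(Y^3)$ gives the first of the following bounds for large $Y$. The others follow from it by Cauchy--Schwarz.
\begin{equation}\label{alpha}
\sum_{p\in\PP,\,p\le2Y}\frac{\log p}{p\alpha_p}\ll\log Y,\qquad\E_{p\sim Y}\alpha_p\gg\frac1{\log Y},\qquad\sum_{p\in\PP,\,Y<p\le Y^2}\frac{\alpha_p}p\gg1 .
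\end{equation}

\subsection{The restricted classes are rarely used}

\begin{lemma}\label{rare}
There are a constant $C_0$ and a set $\A^*\subseteq\A(N)$, omitting $O(\sqrt N\LL^{-300})$ elements, such that
\[
\Pb_{p\sim Y}(a\in\Omega_p)\ll\LL^{-100}\quad\text{and}\quad\E_{p\sim Y}f_p(a)\gg\LL^{-1}
\]
for all $a\in\A^*$ and all $Y\in[\LL^{C_0},N^{1/100}]\cup[N^{9/20},\sqrt N\exp(-\LL^{1/4})]$.
\end{lemma}

\begin{proof}
The second bound follows from the first and \eqref{alpha}. For the first, it suffices to treat powers of two $Y$ within a factor $2$ of the stated ranges. Let $\CC$ consist of the $a\in\A(N)$ with $\Pb_{p\sim Y}(a\in\Omega_p)>\LL^{-100}$. Let $k$ be minimal with $Y^k\ge N^{2/5}$, and put $R=(2Y)^k$ and $\rho=\LL^{-102k}$.

For each $a\in\CC$ there are at least $\rho R$ products $d$ of $k$ distinct primes $p\sim Y$ with $a\in\Omega_p$. By \eqref{lift}, the $a$ belonging to a given $d\le R$ occupy at most $R$ classes modulo $d^2$. By Cauchy--Schwarz there are at least $\rho^2|\CC|^2$ triples $(a,a',d)$ with $d^2\mid a-a'$.

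At most $R|\CC|$ triples have $a=a'$. The others have $a-a'=jd^2$ with $0<|j|\le N^{1/5}$. For fixed $j$, two distinct elements $a_1,a_2$ have at most $N^{o(1)}$ common partners $a'$, by the divisor bound for $a_1-a_2=j(d_1^2-d_2^2)$. By Cauchy--Schwarz each $j$ gives at most $|\CC|^{3/2}N^{o(1)}$ triples. Therefore
\[
|\CC|\ll\rho^{-2}R+\rho^{-4}N^{2/5+o(1)}.
\]
In the first range $R\le N^{0.41+o(1)}$, and $\rho\ge N^{-1/100}$ if $C_0$ is large. In the second range $k=1$. In both cases $|\CC|\ll\sqrt N\LL^{-301}$.
\end{proof}

\subsection{Removing large Fourier coefficients}

\begin{lemma}\label{flat}
There is a constant $C_1$ with the following property. Let $f_p^\flat$ be $f_p$ with all Fourier coefficients of modulus greater than $\LL^{C_1}p^{-1/2}$ deleted. If $N^{49/100}\le X\le\sqrt N\exp(-\LL^{1/4})$, then $\E_{p\sim X}f_p^\flat(a)\gg\LL^{-1}$ for all but $O(\sqrt N\LL^{-300})$ elements $a\in\A(N)$.
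\end{lemma}

\begin{proof}
Let $c>0$ be a small constant, $C=\max(C_0,200/c)$, $C_1=2C$ and $Y=\LL^C$. For $p\sim Y$ write $f_p=f_p'+f_p''$, where $f_p'$ carries the Fourier coefficients of modulus greater than $Y^{-c}$. Let $\A'=\{a\in\A^*:\E_{p\sim Y}f'_p(a)\ge\LL^{-2}\}$.

\step1 Subsets of $\A'$ have many popular differences. Put
\[
K(n)=\E_{p\sim Y}\sum_h|\widehat{f'_p}(h)|e(hn/p).
\]
Over a full period the inner sums are independent, real, of mean zero, and bounded by $Y^c$. Let $k$ be maximal with $(2Y)^k\le\sqrt N$. The dual large sieve applied to $K^k$, and the moment bound for sums of independent variables, give
\[
\sum_{|n|\le N}K(n)^{2k}\ll N\cdot O(kY^{2c-1}\log Y)^k.
\]
So $K(n)\ge Y^{-2c}$ for at most $N^{1/2+4c}$ integers $|n|\le N$.

If $\emptyset\ne\CC\subseteq\A'$, then Cauchy--Schwarz gives $\LL^{-4}\le Y^c\,\E_{a,a'\in\CC}K(a-a')$. Hence $K(a-a')\ge Y^{-2c}$ for at least $Y^{-3c}|\CC|^2$ pairs. It follows that
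\[
\mathcal H=\{h:|\CC\cap(\CC-h)|\ge|\CC|^2N^{-1/2-5c}\}\quad\text{satisfies}\quad|\mathcal H|\ge|\CC|N^{-o(1)}.
\]

\step2 We have $|\A'|<N^{1/2-c}$. Suppose not. Choose $p\in\PP\cap(N^{1/200},N^{1/100}]$ with probability proportional to $(\log p)/p$. Consider a set $\CC\subseteq\A'$ with $|\CC|\ge N^{1/3}$ and sets $S_p\subseteq\F_p\setminus\Omega_p$ such that each $a\in\CC$ lies in $S_p$ with probability $1-o(1)$. Initially take $\CC=\A'$ and $S_p=\F_p\setminus\Omega_p$.

By \eqref{coll}, \eqref{alpha} and Markov's inequality, there is a constant $\kappa>0$ such that $\kappa\le|S_p|/p\le1-\kappa$ with probability at least $3/4$. For these $p$, the function $\partial_p(h)=|S_p\setminus(S_p-h)|/p$ is subadditive and has mean at least $\kappa/2$. By the Cauchy--Davenport theorem, the set $\{h:\partial_p(h)\le\eps\}$ has density $O(\eps)$. Apply \eqref{coll} to $\mathcal H$ and use Cauchy--Schwarz. For a small constant $\eps$, independent of $c$, we find $h\in\mathcal H$ with $\partial_p(h)>\eps$ with probability at least $1/2$.

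Replace $\CC$ by $\CC\cap(\CC-h)$ and $S_p$ by $S_p\cap(S_p-h)$. This lowers the mean of $|S_p|/p$ by at least $\eps/2$, and at most doubles the term $o(1)$. After $j$ rounds $|\CC|\ge N^{1/2-6c2^j}$. If $c$ is small, more than $2/\eps$ rounds are possible, which is absurd.

\step3 A majorant argument. Put $G=\E_{p\sim Y}f''_p$ and
\[
H=\E_{p\sim X}(f_p-f_p^\flat)\cdot\E_{q\sim\sqrt N/X}f_q .
\]
Then $H$ has $O(NY^{-4})$ frequencies, with denominators at most $4\sqrt N$, and its coefficients have square sum $O(\LL^2N^{-1/2})$. Let $H^+$ be obtained by replacing the coefficients by their moduli. Then $|H^+(0)|^2\ll\LL^2Y^{-4}\sqrt N$ and $\sum_{|n|\le2N}|H^+(n)|^2\ll\LL^2\sqrt N$.

The coefficients of $G$ are majorised by those of $G^+(n)=Y^{-c}\,\E_{p\sim Y}\,p1_{p\mid n}$. We have $G^+(0)\ll Y$, and $G^+(n)\ll Y^{-c}\LL$ for $0<|n|\le2N$. The weight $\max(0,1-|n|/2N)$ has non-negative Fourier transform, so
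\[
\sum_{0\le n\le N}|GH(n)|^2\ll\sum_{|n|\le2N}|G^+H^+(n)|^2\ll\LL^4Y^{-2c}\sqrt N\le\LL^{-396}\sqrt N .
\]
On $\A^*\setminus\A'$, both $G$ and the second factor of $H$ are $\gg\LL^{-1}$. So the first factor of $H$ exceeds $\LL^{-2}$ in modulus for only $O(\sqrt N\LL^{-388})$ of these elements. The result now follows from Lemma~\ref{rare}.
\end{proof}

\section{Only quadratic characters detect the summands}\label{sec:transfer}

\begin{prop}\label{transfer}
Let $D$ be a sufficiently large constant and $Y=\LL^D$. For $\ell\sim Y$ let $\phi_\ell:\F_\ell\to\mathbb R$ have mean zero and satisfy
\begin{equation}\label{test}
\|\phi_\ell\|_2\le1,\qquad\|\phi_\ell\|_\infty\le\ell^{1/3},\qquad\max_t|\langle\phi_\ell,\chi_\ell(\cdot-t)\rangle|\le Y^{-1/100}.
\end{equation}
Then $|\E_{\ell\sim Y}\phi_\ell(a)|\le\LL^{-200}$ for all but at most $\sqrt N\LL^{-200}$ elements $a\in\A(N)$.
\end{prop}

\subsection{Proof idea}
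If the proposition fails, Poisson summation produces a large sum of products of Fourier transforms. Cauchy--Schwarz turns it into a sum of the same shape in which the number of certain primes has doubled. The product of Fourier transforms is symmetric in these primes, whereas \eqref{test} makes the permuted copies of the accompanying weight almost orthogonal. After enough rounds the gain from symmetrising exceeds all losses.

Suppose then that more than $\sqrt N\LL^{-200}$ elements violate the conclusion. Let $J$ be a large constant, let $D$ be large in terms of $J$, and put
\[
k=\lfloor J\log\LL\rfloor,\qquad\Delta=\LL^{J^{3/2}}.
\]
Constants implied by $\ll$ and $\asymp$ may now depend on $J$ and $D$. Constants in exponents of $\LL$ are independent of $D$, and also of $J$ unless indicated.

\subsection{A positive statistic}
A \emph{bulk prime} is a random prime in $(\exp\LL^{1/4},\exp\LL^{1/3}]$, taking the value $p$ with probability $1/(\lambda p)$, where $\lambda\asymp\log\LL$. Put $f_p=0$ for $p\equiv1\bmod4$. By \eqref{alpha}, $\E f_p(a)\gg1$ for $a\in\A^*$.

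The integer translates of $\psi(t)=\max(0,1-|t|)$ sum to $1$. By pigeonholing there is $B$ such that at least $\sqrt N\LL^{-201}$ violating elements $a\in\A^*$ satisfy
\[
F_0(a):=\E\,\psi\big(\log(p_1\cdots p_k/B)\big)f_{p_1}(a)\cdots f_{p_k}(a)\ge\LL^{-O(J)},
\]
where $p_1,\dots,p_k$ are independent bulk primes. Define
\[
Y_J=\exp\LL^{1/2},\quad n_J=B^2Y_J^2,\quad Y_i=\sqrt{n_{i+1}}/\Delta,\quad n_i=Y^2Y_i^2n_{i+1}\ \ (0\le i<J),\quad X^2n_0=N\Delta .
\]
We call primes $p\sim X$ \emph{large}, primes $p\sim Y_i$ \emph{pivot primes of type $i$}, and primes $\ell\sim Y$ \emph{test primes}. All these ranges and the bulk range are disjoint, and $\log Y_i\asymp\LL^{1/2}$. In this proof $f_p$ means $f_p^\flat$ for large primes and $\phi_p$ for test primes. Put
\[
F=F_0\cdot\E_{p\sim X}f_p\cdot\prod_{i=0}^J\E_{p\sim Y_i}f_p\cdot(\E_{\ell\sim Y}f_\ell)^J .
\]
Lemmas~\ref{rare} and~\ref{flat} give
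\begin{equation}\label{stat}
\sum_n\beta(n/N)F(n)^2\ge\sqrt N\LL^{-O(J)}.
\end{equation}

We give the $J$ test primes in $F$ the types $0,\dots,J-1$. A \emph{$j$-block} consists of $2k$ bulk primes, two pivot primes of each type $\ge j$ and two test primes of each type $\ge j$. A \emph{$j$-tuple} $\bp$ is a list of $2^j$ such blocks. All its primes are chosen independently, and $\Pi(\bp)$ is their product. Thus $F^2$ is an average over two large primes and a $0$-tuple, with total product $m\asymp N\Delta$.

If a prime is repeated, the corresponding function of $n$ has period $\operatorname{rad}(m)<N$, so only its mean contributes to \eqref{stat}. The mean vanishes unless every prime is repeated, and then it is at most $\sqrt m/\operatorname{rad}(m)$, because $\|f_p\|_2\le1$. Each list of primes has probability at most $\LL^{O(J)}\lambda^{-2k}/m$. Choosing its $r=2k+O(J)$ entries one by one, as new primes or repeats, shows that $\sum1/\operatorname{rad}(m)\le(\lambda+r)^r$. So repetitions contribute at most $\sqrt{N/\Delta}\,\LL^{O(J\log J)}$, which is negligible.

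Write $f_p(n)=p^{-1/2}\sum_hg_p(h)e(hn/p)$. Then $g_p(0)=0$, $g_p(-h)=\overline{g_p(h)}$ and $\|g_p\|_2\le1$. For large primes $|g_p|\le\LL^{C_1}$. For rational $x$ put
\[
G(m;x)=\prod_{p\mid m}g_p(px\bmod p),
\]
where a factor is zero if $px$ is not $p$-integral. We shall define integers $R_j$, weights $W_j(y,y',\bp,s)$ for \emph{integers} $y,y'\in[X/2,3X]$, $j$-tuples $\bp$ and integers $s\ne0$, and sums
\begin{equation}\label{eta}
\eta_j=\sum_{s\ne0}\E_{y,y'\sim X}\E_\bp\,W_j(y,y',\bp,s)\,G(yy'\Pi(\bp);x),\qquad x=\frac s{R_j\,yy'\,\Pi(\bp)} .
\end{equation}
On the support of $W_j$ we shall have $|s|\ll\Delta^{2^{j+1}-1}$, so $|s|$ is smaller than every prime in use. Terms with a repeated prime, or a prime dividing $R_j$, therefore vanish.

Let $R_0=1$. With $m=yy'\Pi(\bp)$, and $b,b'$ the products of the first and last $k$ bulk primes, put
\[
W_0=1_{(y,s)=1}\sqrt{N/m}\;\widehat\beta(sN/m)\,\psi(\log(b/B))\,\psi(\log(b'/B)).
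\]
Poisson summation in \eqref{stat} gives $\eta_0\ge\LL^{-O(J)}$.

\subsection{Repeated use of Cauchy--Schwarz}
Suppose $j<J$ and $\eta_j\ne0$. Write a $j$-tuple as $(\bu,\br,\bp')$, where $\bu$ and $\br$ are its pivot and test primes of type $j$. Fix a value $\br_j$ of $\br$ for which the conditional average in \eqref{eta} has modulus at least $|\eta_j|$. Put $r_j=\Pi(\br_j)$ and $R_{j+1}=R_jr_j$. This number is necessarily squarefree.

Fix a Lipschitz function $\vartheta$ with $1_{[1,2]}\le\vartheta\le1_{[1/2,3]}$. Split a $(j+1)$-tuple $\bp$ into halves $\bp_1,\bp_2$ and define
\begin{equation}\label{rec}
W_{j+1}(y_1,y_2,\bp,s)=1_{(y_1,s)=1}\sum_{s_1,s_2\ne0}\E_\bu\,\mu^2(u)\,u\,1_{y\in\Z}\,\vartheta(y/X)\,V_1\overline{V_2},
\end{equation}
where $u=\Pi(\bu)$, $M_\iota=y_\iota\Pi(\bp_\iota)$ for $\iota=1,2$, and
\[
y=\frac{s_1M_2-s_2M_1}{su},\qquad x_\iota=\frac{s_\iota}{R_{j+1}\,yu\,M_\iota},\qquad
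V_\iota=W_j\big(y,y_\iota,(\bu,\br_j,\bp_\iota),s_\iota\big)\,G(r_j;x_\iota).
\]
In non-zero terms
\begin{equation}\label{ratio}
M_\iota/(yu)\asymp(n_{j+1}/Y_j^2)^{2^j}=\Delta^{2^{j+1}},
\end{equation}
which gives the asserted bound on $s$. Note that $x_1-x_2=s/(R_{j+1}M_1M_2)$.

Let $\widetilde W_j$ be the average of $W_j$ over all permutations of the $2^{j+1}k$ bulk primes. The following estimate is proved in Section~\ref{ssec:key}.

\begin{lemma}\label{key}
Let $j\le J$. Fix the pivot and test primes of a $j$-tuple, distinct and not dividing $R_j$. Let $n$ be the product of the bulk primes and any subset of the fixed primes, and let $x$ be as in \eqref{eta}. Averaging over all integers $y,y'\in[X/2,3X]$ and over the bulk primes, we have
\[
\sum_{s\ne0}\E\,|\widetilde W_j\,G(n;x)|^2\le\big(\LL^{O(J)}\Delta\,4^{-jk}\big)^{2^j}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{transfer}, assuming Lemma~\ref{key}]
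In \eqref{eta} put $\br=\br_j$, $P=yu$, $M=y'\Pi(\bp')$ and $V=W_jG(r_j;x)$. For every integer $y$ we have $G(M;x)=0$ unless $(M,P)=1$. For prime $y$, the factor $G(P;x)$ then depends only on $P$ and $h=s\overline M\bmod P$, and its square sum over $h$ is at most $\mu^2(u)P$. Apply Cauchy--Schwarz and extend $y$ to all integers:
\[
|\eta_j|^2\ll\LL\sum_{y\in\Z}\vartheta(y/X)\,\E_\bu\,\mu^2(u)\,u\sum_{h\bmod P}\Big|\E_{y',\bp'}\sum_{s\equiv hM\bmod P}V\,G(M;x)\Big|^2 .
\]
Expanding the square gives pairs with $s_1M_2-s_2M_1=sP$ for an integer $s$.

Suppose $s\ne0$. As $s,s_1,s_2$ are smaller than all the primes, $(M_1,M_2)=1$ if and only if $(P,M_1M_2)=1$. Hence
\[
G(M_1;x_1)\overline{G(M_2;x_2)}=G(M_1M_2;x_1-x_2).
\]
Indeed, both sides vanish unless $M_1M_2$ is squarefree and coprime to $R_{j+1}P$. In that case $x_2$ is integral at the primes of $M_1$, and $x_1$ at those of $M_2$. So the terms with $s\ne0$ sum to exactly $\eta_{j+1}$.

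If $s=0$, then $M_1=M_2$ and $s_1=s_2$. Once $M$ is given we may replace $W_j$ by $\widetilde W_j$. Each value of $M$ has probability at most
\[
\LL^{O(J2^j)}(2^{j+1}k/\lambda)^{2^{j+1}k}M^{-1}=\big(\LL^{O(J\log J)}4^{jk}\big)^{2^j}M^{-1}.
\]
Apply Cauchy--Schwarz to the average over the tuples with a given $M$. Then use $|g_{y'}|\le\LL^{C_1}$ and extend $y'$ to all integers. By \eqref{ratio} and Lemma~\ref{key}, the terms with $s=0$ contribute at most $(\LL^{O(J\log J)}/\Delta)^{2^j}$. Thus
\[
|\eta_j|^2\ll\LL|\eta_{j+1}|+\big(\LL^{O(J\log J)}/\Delta\big)^{2^j}.
\]
By induction $|\eta_j|\ge\LL^{2-CJ2^j}$ for all $j\le J$, with $C$ independent of $J$.

On the other hand, we may replace $W_J$ by $\widetilde W_J$ in $\eta_J$. Cauchy--Schwarz, the bound on $g_y,g_{y'}$ and Lemma~\ref{key} give
\[
|\eta_J|^2\ll\Delta^{2^{J+1}}\big(\LL^{O(J)}\Delta\,4^{-Jk}\big)^{2^J}\le\big(\LL^{O(J^{3/2})-J^2}\big)^{2^J}.
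\]
For large $J$ these bounds are incompatible.
\end{proof}

\subsection{Proof of Lemma~\ref{key}}\label{ssec:key}
We may suppose that the bulk primes are distinct. For $p\mid n$, the quantity $|g_p(px)|^2$ is a function of $(y,y')\bmod p$ with mean at most $1$. Add a non-negative constant to make the mean exactly $1$, and let $G^*\ge|G(n;x)|^2$ be the product of the resulting functions. We bound $\sum_s\E\,G^*|\widetilde W_j|^2$.

\step1 Unfolding. Iterating \eqref{rec} produces a complete binary tree of height $j$. A node $v$ of height $i$ carries a \emph{label} $0<|s_v|\ll\Delta^{2^{i+1}-1}$, numbers $y_v,y'_v,x_v$, and the product $b_v$ of the bulk primes below it. A node $v$ of height $i+1$, with children $v1,v2$, also carries random \emph{hidden} pivot primes of type $i$ with product $u_v$. We have
\begin{gather}
y_{v1}=y_{v2}=\frac{s_{v1}M_{v2}-s_{v2}M_{v1}}{s_vu_v},\qquad y'_{v1}=y_v,\qquad y'_{v2}=y'_v,\label{tree}\\
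x_{v1}-x_{v2}=x_v,\qquad\frac{x_{v1}}{x_{v2}}=\frac{s_{v1}M_{v2}}{s_{v2}M_{v1}}.\label{tri}
\end{gather}
Here $M_{v\iota}$ is $y'_{v\iota}b_{v\iota}$ times a product of pivot and test primes of types greater than $i$. Then
\begin{equation}\label{unfold}
W_j=\sum_{\text{labels}}\E_{\text{hidden}}\Big(\prod_v\mu^2(u_v)u_v\Big)1_{\mathcal I}\;\Xi\prod_{\ell\mid R_j}\Gamma_\ell .
\end{equation}
The event $\mathcal I$ says that every $y_v$ is an integer coprime to $s_v$. For $\ell\mid r_i$, the factor $\Gamma_\ell$ is the product of $g_\ell(\pm\ell x_v)$ over the nodes of height $i$, with opposite signs at siblings. The factor $\Xi$ collects the continuous weights, and $|\Xi|\le1$. On its support the coefficients of $y_v,y_v'$ in \eqref{tree} are at most $\LL^{O_J(1)}$. Hence $\Xi$ is an $\LL^{O_J(1)}$-Lipschitz function of the logarithms of $y$, $y'$ and the bulk primes.

\step2 The total mass. Given the data at a node of height $i+1$, at most one triple $(s_1,s_2,P)$ with $P=yu$ contributes to \eqref{rec}. For two such triples,
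\[
s(Ps_1'-P's_1)=(s_1s_2'-s_1's_2)M_1 .
\]
Since $(s,M_1)=1$, we have $M_1\mid Ps'_1-P's_1$. By \eqref{ratio} this integer is $O(M_1/\Delta)$, so it vanishes. As $(P,s_1)=(P',s'_1)=1$, the triples agree.

Moreover $\E_\bu\,u1_{u\mid P}\ll\LL^{2^{i+1}}$. So the sum \eqref{unfold}, taken with $|\Xi|$ and without the $\Gamma_\ell$, is at most $\LL^{O(J2^j)}$. By Cauchy--Schwarz,
\begin{equation}\label{same}
|W_j|^2\le\LL^{O(J2^j)}\sum_{\text{labels}}\E_{\text{hidden}}\Big(\prod_v\mu^2(u_v)u_v\Big)1_{\mathcal I}\prod_\ell|\Gamma_\ell|^2 .
\end{equation}

\step3 Reduction to a local model. Fix all labels. We treat together a term of \eqref{same}, and a term in the product of \eqref{unfold} with the conjugate of a copy in which the bulk primes are permuted. Put $\Theta_\ell=|\Gamma_\ell|^2$ and $\Xi=1$ in the first case. In the second case put $\Theta_\ell=\Gamma_\ell\overline{\Gamma'_\ell}$, and let $\mathcal I$, $\Xi$ and products over $v$ refer to both trees.

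Let $Q_0=R_j\prod_vs_v^2$, which is at most a fixed power of $\LL$. In the \emph{local model}, $y,y'$ are uniform in $\prod_{p\mid Q_0}\Z_p$ and the bulk primes are replaced by uniform units, all independently. Let $\mathcal I_0$ be the part of $\mathcal I$ that concerns the primes dividing the labels. We claim that for every fixed $A$,
\begin{equation}\label{model}
\Big|\E\,G^*\Big(\prod_v\mu^2(u_v)u_v\Big)1_{\mathcal I}\,\Xi\prod_\ell\Theta_\ell\Big|\le\LL^{O(J2^j)}\max_{\text{hidden}}\Pb(\mathcal I_0)\prod_\ell|\E\Theta_\ell|+O(\LL^{-A}).
\end{equation}
On the left we average over $y,y'$ and the bulk and hidden primes. On the right we use the local model.

First average over $y,y'$. Apart from $\Xi$, the expression is periodic, with period and size $N^{o(1)}$. So we may average $\Xi$ and the periodic part separately, with error $O(N^{-1/3})$. The latter average factors by the Chinese remainder theorem, and $G^*$ contributes $1$.

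Let $q$ be a hidden prime of type $i$. By \eqref{tree}, integrality at $q$ amounts to the vanishing modulo $q$ of the linear forms $L_v(y,y')=u_vy_{v1}$, for the nodes $v$ with $q\mid u_v$. The coefficients of these forms involve no hidden primes of types $\le i$. Each $L_v$ is non-zero modulo $q$, since the map $(y,y')\mapsto(y_v,y'_v)$ is invertible modulo $q$. So $q$ contributes a factor $q^{-1}$ if it divides all the determinants $\det(L_v,L_{v'})$, and $q^{-2}$ otherwise.

Each hidden entry takes a given value $q$ with probability $O(\LL/q)$, and there are $O(J2^j)$ entries. Fix the pattern of coincidences among them. The probability of the hidden primes, multiplied by $\prod u_v$ and by the factors just found, is then at most $\LL^{O(J2^j)}\prod q^{-1}$, the product being over the distinct hidden primes. So this measure is at most $\LL^{O(J2^j)}$ times the law of independent distinct primes.

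The numerator of each determinant is an integer polynomial of degree $O_J(k)$ in the bulk primes and the hidden primes of types greater than $i$. Its values have modulus at most $N$. If it is not the zero polynomial, it vanishes with probability $O(\LL\exp(-\LL^{1/4}))$, by the Schwartz--Zippel argument. A non-zero value has $O(\LL)$ prime factors, so the independent prime $q$ divides it with at most that probability. At negligible cost we may therefore replace the factors $q^{-1}$, $q^{-2}$ by their generic values, which do not depend on the bulk primes. We may also drop the condition that the bulk primes be distinct.

For fixed hidden primes, what remains is a Lipschitz function of the logarithms of the bulk primes, times a function of their residues modulo $Q_0$ that is bounded by a fixed power of $\LL$. Split the bulk range into intervals $(t,t+t\LL^{-A'}]$, with $A'$ large, and apply Siegel--Walfisz on each. This proves \eqref{model}.

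\step4 Computations in the local model. The product $b_v$ at the root and the $b_{v1}$ at all internal nodes are independent uniform units. We reveal them from the root downwards.

Suppose the conditions $\mathcal I_0$ hold down to $v$. Since $b_{v2}=b_v/b_{v1}$ and $y_v$ is a unit modulo $s_v$, the integrality of $y_{v1}$ fixes $b_{v1}^2$ modulo $s_v/(s_v,s_{v2})$. This has probability at most $\LL^{o(1)}(s_v,s_{v2})/|s_v|$. The sum of this bound over $s_v$ is $\LL^{o(1)}$, uniformly in $s_{v2}$. Summing over the labels from the root downwards gives, for a single tree,
\begin{equation}\label{labels}
\sum_{\text{labels}}\max_{\text{hidden}}\Pb(\mathcal I_0)\le\LL\,\Delta^{2^j},
\end{equation}
where the root label is included.

Now let $\ell\mid r_i$. A \emph{cut} is a set of nodes of height $\ge i$ that meets each path from the root to a leaf exactly once. If $\Gamma_\ell\ne0$, all $y_v,y'_v$ at heights $\ge i$ are units modulo $\ell$. On the event that those in a given cut are units, the vector $(\ell x_v\bmod\ell)_{v\in\text{cut}}$ takes each value with probability $O(\ell^{-|\text{cut}|})$. Indeed, at the root each value has probability at most $1/\ell$. At a node $v$, \eqref{tri} shows that $x_{v1}/x_{v2}$ is a known unit times $b_{v1}^{-2}$, so each pair of values at the children has probability at most $2/(\ell-1)$. The values on the cut determine all values above it. In particular
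\begin{equation}\label{gl2}
\E|\Gamma_\ell|^2\ll1 .
\end{equation}

\step5 Cancellation. Suppose the two trees induce different unordered partitions of the bulk primes into blocks. Then two bulk primes share a leaf in the second tree but not in the first. Let $v$, of height $i+1$, be the node of the first tree at which they separate, and take any $\ell\mid r_i$.

Multiply their residues modulo $\ell$ by $t$ and $t^{-1}$, and average over $t\in\F_\ell^\times$. This preserves the model. It does not change $\Gamma'_\ell$, or $h_0=\ell x_v\bmod\ell$, or the factors of $\Gamma_\ell$ away from $v1$ and $v2$. By \eqref{tri}, $x_{v1}/x_{v2}$ runs uniformly over a square class. Up to conjugation, the two remaining factors average to
\[
\Psi_\pm(h_0)=\frac1{\ell-1}\sum_{h_1-h_2=h_0}g_\ell(h_1)\overline{g_\ell(h_2)}\,\big(1\pm\chi_\ell(h_1h_2)\big).
\]
The ratio $1$ contributes nothing, since it corresponds to $\ell\mid y_{v1}$.

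The Fourier coefficients of $g_\ell$ have moduli $\ell^{-1/2}|\phi_\ell(t)|$, and those of $g_\ell\chi_\ell$ have moduli $|\langle\phi_\ell,\chi_\ell(\cdot-t)\rangle|$. By Parseval and \eqref{test}, $\|\Psi_\pm\|_2\ll Y^{-1/100}$. Now use Cauchy--Schwarz, \eqref{gl2} for $\Gamma_\ell'$, and the cut formed by $v$ and the nodes of height $i$ not below $v$. This gives
\begin{equation}\label{cancel}
\E\,\Gamma_\ell\overline{\Gamma'_\ell}\ll Y^{-1/100}.
\end{equation}

\step6 Conclusion. Expand $|\widetilde W_j|^2$ as an average over pairs of permutations. The proportion of pairs inducing the same partition is
\[
(2^j)!\,((2k)!)^{2^j}/(2^{j+1}k)!\le\LL\,4^{-jk2^j}.
\]
By \eqref{same}--\eqref{gl2}, each such pair contributes at most $(\LL^{O(J)}\Delta)^{2^j}$. By \eqref{model}, \eqref{gl2} and \eqref{cancel}, each other pair contributes at most $\LL^{O_J(1)}Y^{-1/100}$, as there are $\LL^{O_J(1)}$ choices of labels. This is less than $4^{-Jk2^J}$ when $D$ is large in terms of $J$.\qed

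\subsection{The shape of $\Omega_p$}

\begin{prop}\label{local}
There are $c>0$, signs $\eps_p$ and integers $t_p$ such that $\xi_p(n)=\eps_p\chi_p(n-t_p)$ satisfies
\[
\E_{p\sim Y}\|\xi_p-1+2\cdot1_{\Omega_p}\|_1\ll Y^{-c}\qquad\text{for all large }Y.
\]
\end{prop}

\begin{proof}
Choose $\eps_p,t_p$ to minimise the norm. Given $Y$, define $N$ by $Y=\LL^D$. In this proof ``most'' means all but a proportion $O(1/\LL)$ of the primes $\ell\sim Y$. Write $\sigma=\sigma_{\A(N),\ell}$ and $\chi^t=\chi_\ell(\cdot-t)$, so that $\langle\chi^s,\chi^t\rangle=1_{s=t}-1/\ell$. By \eqref{coll}, most $\ell$ have $\|\sigma\|_2\le\LL$. For these put
\[
\tilde\sigma=\sigma1_{\sigma\le\ell^{1/4}},\qquad\Phi=1+\sum_tc_t\chi^t,\qquad E=\tilde\sigma-\E\tilde\sigma-\sum_tc_t\chi^t,
\]
where $c_t=\langle\tilde\sigma,\chi^t\rangle$ if this exceeds $Y^{-1/100}$ in modulus, and $c_t=0$ otherwise. Then $\sum c_t^2\le\LL^2$, $\sum|c_t|\le Y^{1/50}$ and $\|\sigma-\tilde\sigma\|_1\le\LL^2\ell^{-1/4}$. Since $|E|\le1+Y^{1/50}$ wherever $\sigma\ne\tilde\sigma$, we get $\langle E,\sigma\rangle=\|E\|_2^2+O(Y^{-1/5})$.

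Put $\phi_\ell=E/(2\LL)$ for these primes and $\phi_\ell=0$ for the others. Then \eqref{test} holds. Apply Proposition~\ref{transfer}, and apply \eqref{coll} to its exceptional set, enlarged to $\lceil\sqrt N\LL^{-200}\rceil$ elements. This gives $\E_\ell\langle\phi_\ell,\sigma\rangle\ll\LL^{-195}$. So $\|\sigma-\Phi\|_1\ll\LL^{-90}$ for most $\ell$.

The same argument for $\B$, followed by a reflection, approximates $\sigma_{-\B(N),\ell}$ by a function $\Phi'=1+\sum c'_t\chi^t$. By Lemma~\ref{rare} and the definition of $\Omega_\ell$, most $\ell$ satisfy
\begin{equation}\label{supp}
\|\Phi1_{\Omega_\ell}\|_1+\|\Phi'(1-1_{\Omega_\ell})\|_1\ll\LL^{-90}.
\end{equation}
By Weil's bound, the moments of $\Phi,\Phi'$ of total degree at most $8$ change by $O(Y^{-1/3})$ when the $\chi^t$ are replaced by independent random signs. In particular $\|\Phi\|_8,\|\Phi'\|_8\ll\LL$. Interpolating with \eqref{supp} gives $\|\Phi\Phi'\|_2\ll\LL^{-11}$. Therefore
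\[
\Big(1+\sum_tc_tc'_t\Big)^2+\sum_t(c_t+c'_t)^2+\sum_{s<t}(c_sc'_t+c_tc'_s)^2\ll\LL^{-22}.
\]
Hence $\sum c_t^2=1+O(\LL^{-10})$ and $\sum_{s\ne t}c_s^2c_t^2\ll\LL^{-20}$, so some $c_t$ is $\pm1+O(\LL^{-10})$. Thus $\Phi$ and $\Phi'$ are within $O(\LL^{-5})$ of $1\pm\chi^t$ and $1\mp\chi^t$ in $L^2$. With \eqref{supp}, this proves the proposition for $c=1/D$.
\end{proof}

The sets $\Omega_p$ do not depend on $N$, so we may use Proposition~\ref{local} at any scale. Combined with \eqref{coll}, Cauchy--Schwarz and Lemma~\ref{rare}, it gives a constant $C_2\ge2$ such that
\begin{equation}\label{bias}
\Pb_{p\sim Y,\,a\in\A(N)}(\xi_p(a)\ne1)+\Pb_{p\sim Y,\,b\in\B(N)}(\xi_p(-b)\ne-1)\ll\LL^{-100}\qquad(\LL^{C_2}\le Y\le N^{1/100}).
\end{equation}

\section{The summands consist of squares}\label{sec:squares}

\subsection{A common rational centre}
Call $p\in\PP$ \emph{good} if $\Pb_{a\in\A(N)}(\xi_p(a)\ne1)\le\LL^{-10}$.

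\begin{lemma}\label{centre}
Let $k=\LL^{1/5}+O(1)$ be even and define $Y$ by $Y^{k-3/2}=N$. There are integers $1\le q\le Y^{o(1)}$ and $|n|\le NY^{o(1)}$ such that $qt_p\equiv n\bmod p$ for $Y^{1-o(1)}$ good primes $p\sim Y$.
\end{lemma}

\begin{proof}
Let $\RR$ be the set of good primes $p\sim Y$. Let $L$ be a product of $K=\lfloor\LL^{3/4}\rfloor$ distinct good primes $p\sim\LL^{C_2}$. By \eqref{bias}, almost all primes in both ranges are good. Since $\log Y\sim\LL^{4/5}$, both $L$ and $\LL^k$ are $Y^{o(1)}$.

\step1 Amplification. Put $\xi_m=\prod_{p\mid m}\xi_p$, and let $m$ be a random product of $k$ distinct primes of $\RR$. Express the sum over distinct $k$-tuples through power sums, indexed by permutations of $k$ letters. At most $k^j$ permutations move $j$ letters, and each has at most $j/2$ non-trivial cycles. So, with $F=\E_{p\in\RR}\xi_p$,
\[
\Big||\RR|^{-k}\sum_{\text{distinct}}\xi_{p_1}\cdots\xi_{p_k}-F^k\Big|\le\sum_{j=2}^k\Big(\frac k{\sqrt{|\RR|}}\Big)^j|F|^{k-j}\le\frac{F^k}2+\Big(\frac{2k}{\sqrt{|\RR|}}\Big)^k .
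\]
The last term is $N^{-1/2}Y^{-3/4+o(1)}$. For most $a\in\A(N)$ we have $F(a)^k\ge\frac12$, and the non-negative weight $\prod_{p\mid L}(1+\xi_p(a))$ equals $2^K$. Hence
\[
\E_m\sum_{d\mid L}\sum_n\beta(n/N)\xi_{md}(n)\gg2^K\sqrt N\LL^{-5}.
\]
Choose $0\le t<mL$ with $t\equiv t_p\bmod p$ for all $p\mid mL$. Put $\theta=-t/m$ and $H=m/N=Y^{3/2+o(1)}$. Apply Poisson summation modulo $md$. Opposite frequencies give conjugate terms. Write each positive frequency as $uv^2$ with $u$ squarefree; then $v<Y$, so $(v,m)=1$. We obtain
\begin{equation}\label{amp}
\E_m\Big|\sum_{u\ge1}\mu^2(u)\chi_m(u)a(u)\Big|\gg2^K\LL^{-5},\qquad
a(u)=\sum_{v\ge1}\sum_{d\mid L}\frac{c_d\chi_d(uv^2)}{\sqrt{Hd}}\,\widehat\beta\Big(\frac{uv^2}{Hd}\Big)e\Big(\frac{uv^2\theta}d\Big).
\end{equation}
Here $|c_d|=1$, and $c_d$ is independent of $m$ because $m\equiv1\bmod4$. Trivially $a(u)\ll2^Ku^{-1/2}$.

\step2 The terms $u>L^2$. First regard $H$ and $\theta$ as fixed. The Fourier coefficients of $\chi_d\chi_{d'}$ modulo $L$ are at most $(d,d')/\sqrt{dd'}$. So its sum against any additive character, over a subinterval of $(U,2U]$ with $U\ge L^2$, is $O(U(d,d')/\sqrt{dd'})$. Also $\sum_{d,d'\mid L}(d,d')/\sqrt{dd'}\ll2^K$, and only those $d$ with $Hd\ge Uv^2$ contribute. By partial summation, the part of $a(u)$ with a given $v$ has square sum $O(2^K/v^2)$ over $(U,2U]$. Hence $\sum_{u>L^2}|a(u)|^2\ll2^K\LL^3$.

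Let $r=\lfloor\LL^{1/10}\rfloor$, and let $\omega(u)$ count prime factors. Cauchy--Schwarz and the trivial bound give
\[
\sum_{u>L^2}\mu^2(u)(2r)^{\omega(u)}|a(u)|^2\le2^{3K/2}\LL^{O(r^2)}=2^{(3/2+o(1))K}.
\]
Expand the $2r$-th moment below. Terms in which the product of the $u$'s is not a square are sums of non-principal characters, and contribute $Y^{O(r)}=N^{o(1)}$. The other terms are bounded using Bonami's inequality \cite{Bo}, which states that $\|\sum_ub_u\prod_{p\mid u}\epsilon_p\|_{2r}^2\le\sum_u(2r-1)^{\omega(u)}b_u^2$ for real $b_u$, squarefree $u$ and independent signs $\epsilon_p$. Thus
\[
\sum_{m\le(2Y)^k,\ m\text{ odd}}\Big|\sum_{u>L^2}\mu^2(u)\chi_m(u)a(u)\Big|^{2r}\le(2Y)^k2^{(3/2+o(1))Kr}.
\]
Each value of our random $m$ has probability $Y^{o(1)}(2Y)^{-k}$. So the inner sum exceeds $2^{0.9K}$ with probability at most $Y2^{-Kr/4}$, which is smaller than every fixed power of $1/Y$. A union bound over a grid of mesh $Y^{-10}$ makes this uniform in $H$ and $\theta\in[-L,0]$. Hence the terms $u>L^2$ contribute $O(2^{0.9K})$ to \eqref{amp}.

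\step3 The terms $u\le L^2$. Their absolute values sum to at most $L^2$, so with probability at least $L^{-2}$ they sum to at least $1$. For such $m$, pigeonholing, M\"obius inversion and partial summation give $u\le L^2$, $d'\mid d\mid L$ and $V\le\sqrt{HL}$ with
\[
\Big|\sum_{v\le V}e(ud'^2v^2\theta/d)\Big|\ge\sqrt H\,L^{-4}.
\]
By Lemma~\ref{weyl}, $\|q\theta\|\le L^{O(1)}/H$ for some $1\le q\le L^{O(1)}$. That is, $qt\equiv n\bmod m$ for some $|n|\le NY^{o(1)}$.

Fix the most frequent $q$. For $n$ in this range let $\rho(n)$ count the $p\in\RR$ with $qt_p\equiv n\bmod p$. Then, in terms of falling factorials,
\[
\sum_n(\rho(n))_k\ge|\RR|^kY^{-o(1)},\qquad\sum_n(\rho(n))_{k-1}\le|\RR|^{k-1}.
\]
The second bound holds because any $k-1$ of the primes have product at least $NY^{1/2}$, and so determine $n$. It follows that $\rho(n)\ge Y^{1-o(1)}$ for some $n$.
\end{proof}

\subsection{From local to global squares}
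The \emph{kernel} of a non-zero integer is the squarefree integer in its square class.

\begin{lemma}\label{kernel}
Let $\RR$ be a non-empty set of primes $p\sim Y$, where $Y\le N$, and let $j=\lceil6\LL/\log Y\rceil$. There are $O((8jY/|\RR|)^j)$ squarefree $u$ with $|u|\le N^2$ and $\Pb_{p\in\RR}(\chi_p(u)=\eps_p)\ge\frac9{10}$.
\end{lemma}

\begin{proof}
The vectors $(\chi_m(u))$, indexed by the odd $m\le(2Y)^j$, have inner products $O(N^4)$ for distinct $u$. So their Gram matrix has norm $O((2Y)^j)$. For the $u$ in question,
\[
2^{-j}\le(\E_{p\in\RR}\eps_p\chi_p(u))^j=\sum_ma_m\chi_m(u),\qquad\sum_ma_m^2\le j!\,|\RR|^{-j}.
\]
Square and sum over $u$.
\end{proof}

\begin{prop}\label{squares}
We have $\A,\B\subseteq\Sq$.
\end{prop}

\begin{proof}
\step1 The centre is independent of the scale. Take $q,n$ from Lemma~\ref{centre} and put $\tau=n/q$. Most $a\in\A(N)$ satisfy $\chi_p(q(qa-n))=\eps_p$ for nine tenths of the primes found there. By Lemma~\ref{kernel}, these numbers $q(qa-n)$ have $N^{o(1)}$ different kernels. So there are $u\ne0$ and a set $\mathcal V\subseteq[1,N^{1/2+o(1)}]$ of size $N^{1/2-o(1)}$ with $\tau+uv^2/q^2\in\A(N)$ for all $v\in\mathcal V$. In particular $|u|\le N^{o(1)}$.

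Let $p\sim Y'$ with $N^{1/200}\le Y'\le N^{1/100}$. Suppose $v_0\ne0$ in $\F_p$ and $\tau+uv_0^2/q^2\in\Omega_p$. By \eqref{lift}, the elements of $\mathcal V$ in the class $v_0$ lie in one class modulo $p^2$, so there are at most $|\mathcal V|/(2p)$ of them. The large sieve gives
\[
\sum_{p\sim Y'}p\sum_{c\bmod p}\Big(|\mathcal V\cap(c+p\Z)|-\frac{|\mathcal V|}p\Big)^2\le N^{1/2+o(1)}|\mathcal V|.
\]
So almost all $p\sim Y'$ have only $o(p)$ such classes $v_0$. If $t_p\not\equiv\tau$, however, then $p/4+O(1)$ classes $c$ satisfy both $\xi_p(c)=-1$ and $\chi_p(u(c-\tau))=1$. By Proposition~\ref{local}, $t_p\equiv\tau\bmod p$ for almost all $p\sim Y'$.

If $N\le N'\le N^2$, the two resulting rationals $\tau$ have height at most $N^3$ and agree modulo almost all $p\sim N^{1/100}$. They are therefore equal. So $\tau$ is a fixed rational, which we now write in lowest terms as $n/q$.

\step2 There is one kernel. By \eqref{bias}, for all but a proportion $O(\LL^{-100})$ of the $a\in\A(N)$ and $b\in\B(N)$, the kernels $u$ of $q(qa-n)$ and $q(qb+n)$ satisfy $\Pb_{p\sim Y'}(\chi_p(u)=\eps_p)\ge\frac9{10}$. By Lemma~\ref{kernel} there are $\LL^{O(1)}$ such kernels. Each accounts for $O(\sqrt{N/|u|})$ elements, so those with $|u|>\LL^C$ are negligible for a large constant $C$.

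Two kernels $u,u'$ of modulus at most $\LL^C$ have $\chi_p(uu')=1$ for four fifths of the $p\sim Y'$. By Siegel--Walfisz they are equal. The same comparison for $N$ and $N'$ shows that this kernel $u$ is independent of $N$. It is positive, as $\A$ is unbounded above.

Put $\alpha=u/q^2$. Apart from $O(\sqrt N\LL^{-50})$ exceptions, the elements of $\A(N)$ lie in $\tau+\alpha\Sq$ and those of $\B(N)$ lie in $-\tau+\alpha\Sq$.

\step3 There are no exceptions. Let $\mathcal V=\{v\ge1:\tau+\alpha v^2\in\A\}$. By Step 2, almost all primes $p\equiv1\bmod4$ up to $N$ have the form $\alpha(v^2+v'^2)$ with $v\in\mathcal V$. By an upper bound sieve, a given $v$ produces $O(\sqrt N\LL^{-1}v/\varphi(v))$ of them. As $v/\varphi(v)$ has bounded mean square, $\mathcal V$ has positive lower density.

Let $b\in\B$ and suppose that $r=(b+\tau)/\alpha$ is not the square of a rational. Then $\chi_p(-r)=1$ for a positive proportion of the primes in $\PP$. Since $\alpha(v^2+r)\in\Sq+\Sq$ for $v\in\mathcal V$, the set $\mathcal V$ omits $2(p-1)$ classes modulo $p^2$ for each large such $p$. So $\mathcal V$ has density zero, a contradiction.

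Hence $(b+\tau)/\alpha$ is a rational square for every $b\in\B$, and by symmetry so is $(a-\tau)/\alpha$ for every $a\in\A$. Taking $a=b=0$ gives $\tau=0$. Finally $1\in\A\cup\B$, so $\alpha$ is a square.
\end{proof}

\section{Sharp bounds and explicit constructions}\label{sec:sharp}

\subsection{The local extremal problem}
Let $W'$ be a product of distinct primes $p\equiv1\bmod4$, with $5\mid W'$. Call $\RR\subseteq\Z/W'\Z$ \emph{independent} if $(u^2+v^2,W')>1$ for all $u,v\in\RR$.

\begin{lemma}\label{extremal}
If $\RR_1,\RR_2$ are independent, then
\[
|\RR_i|+2|\{u\in\RR_i:5\nmid u\}|\le\tfrac15W',\qquad|\RR_1\cup\RR_2|\le\tfrac{17}{65}W'.
\]
\end{lemma}

We reduce this to intersecting families. For those the bound $\frac15$ is a known weighted Erd\H os--Ko--Rado theorem (see \cite{STT}), and the use of a correlation inequality for unions is due to Kleitman \cite{Kl}.

\begin{proof}
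Generate a uniform residue $u$ as follows. Choose a uniform unit $c$ and a random set $I$ containing each $p\mid W'$ independently with probability $1/p$. Let $u\equiv0\bmod p$ for $p\in I$, and $u\equiv c\bmod p$ otherwise.

Fix $c$. Two disjoint sets $I$ give residues with $u^2+v^2\equiv c^2$ or $2c^2$ modulo each $p$. So the sets $I$ with $u\in\RR_i$ form an intersecting family, as does its upward closure $\mathcal F_i$. Put
\[
a_i=\Pb(I\in\mathcal F_i\mid5\notin I)\le b_i=\Pb(I\in\mathcal F_i\mid5\in I).
\]
The primes other than $5$ are at least $13$. We can therefore couple thirteen pairwise disjoint copies $I_0,\dots,I_{12}$ of $I\setminus\{5\}$. At most one of $I_0\cup\{5\},I_1,\dots,I_{12}$ belongs to $\mathcal F_i$. Hence $b_i+12a_i\le1$ and $a_i\le\frac1{13}$. The first assertion follows, because $\frac15b_i+3\cdot\frac45a_i\le\frac15$.

By the Harris--Kleitman inequality, two decreasing events in a product space are positively correlated. Thus
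\[
\Pb(I\notin\mathcal F_1\cup\mathcal F_2)\ge\tfrac15(1-b_1)(1-b_2)+\tfrac45(1-a_1)(1-a_2)\ge\tfrac{144}5a_1a_2+\tfrac45(1-a_1)(1-a_2).
\]
The right side is linear in each variable. Its values at the corners of $[0,\frac1{13}]^2$ are $\frac45$, $\frac{48}{65}$, $\frac{48}{65}$ and $\frac{144}{169}$. So it is at least $\frac{48}{65}$.
\end{proof}

\subsection{Proof of Theorem~\ref{structure}}
Proposition~\ref{squares} gives $\A_1,\A_2\subseteq\Sq$. Suppose $u+iv=d(1+i)\varpi$ with $1\le u,v\le X$, where $\varpi$ is a Gaussian prime and $d$ has no prime factor $p\equiv1\bmod4$. Then $u^2+v^2$ has only one representation as a sum of two squares, up to order. Since it lies in $\A_1+\A_2$,
\begin{equation}\label{forced}
\{u,v\}\not\subseteq\ZZ_1,\qquad\{u,v\}\not\subseteq\ZZ_2,\qquad u\notin\ZZ_1\cap\ZZ_2 .
\end{equation}

Let $\delta>0$ and take $w$ as in Corollary~\ref{pair}. Write $W=W'W''$, where $W'$ collects the primes $p\equiv1\bmod4$. Every positive integer is uniquely $du$, where $d$ is composed of primes dividing $W''$ and $(u,W'')=1$. Choose $d_0$ so that the integers with $d>d_0$ have density less than $\delta$. Partition the other integers up to $X$ into finitely many cells, according to $d$ and $u\bmod W''$.

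Fix a cell and split it into classes according to $u\bmod W'$. Let $\RR_i$ be the set of classes containing at least $\delta X/(dW)$ elements of $\ZZ_i$. If $du,dv$ lie in the cell, then $u,v$ are odd and no odd prime factor of $W''$ divides $u^2+v^2$. By Corollary~\ref{pair} and \eqref{forced}, $\RR_1$ and $\RR_2$ are independent.

For every class $c_1$ there is a class $c_2$ with $(c_1^2+c_2^2,W')=1$. Apply Corollary~\ref{pair} with $\mathcal X_2$ equal to the whole class $c_2$. By \eqref{forced}, each class contains fewer than $\delta X/(dW)$ elements of $\ZZ_1\cap\ZZ_2$.

Now apply Lemma~\ref{extremal} in each cell, noting that $5\nmid d$, and sum. The three estimates hold with errors $O(\delta X)$ for large $X$, and $\delta$ is arbitrary.\qed

\subsection{Proof of Theorem~\ref{main}}
The inequalities follow from Theorem~\ref{structure} with $X=\sqrt x$, since a translation changes each counting function by $O(1)$. For optimality put
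\[
\A_1=\Sq\setminus\{u^2:u\ge1,\ 5\mid u\},\qquad\A_2=\Sq\setminus\{u^2:u\ge1,\ 13\mid u,\ 5\nmid u\}.
\]
Every positive element of $\Sq+\Sq$ is the norm of a Gaussian integer $u+iv$ divisible by at most one of the two primes above $5$, and at most one of the two above $13$. Then neither $5$ nor $13$ divides both $u$ and $v$. So each $\A_i$ contains at least one of $u^2,v^2$. Since $\A_1\cup\A_2=\Sq$, one of $(u^2,v^2)$ and $(v^2,u^2)$ lies in $\A_1\times\A_2$.

Thus $\A_1,\A_2$ is a decomposition, with counting functions asymptotic to $\frac45\sqrt x$ and $\frac{61}{65}\sqrt x$. Replacing one or both summands by $\Sq$, and exchanging the summands, gives the other four vertices of the pentagon.\qed

\begin{thebibliography}{99}
\bibitem{Bo} A. Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann. Inst. Fourier 20 (1970), 335--402.
\bibitem{EH} C. Elsholtz and A. J. Harper, \emph{Additive decompositions of sets with restricted prime factors}, Trans. Amer. Math. Soc. 367 (2015), 7403--7427.
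\bibitem{ES} C. Elsholtz and J. Stadlmann, \emph{The large sieve inequality and additive decompositions of sums of squares}, arXiv:2610.20554.
\bibitem{FI} \'E. Fouvry and H. Iwaniec, \emph{Gaussian primes}, Acta Arith. 79 (1997), 249--287.
\bibitem{Ga} P. X. Gallagher, \emph{A larger sieve}, Acta Arith. 18 (1971), 77--81.
\bibitem{GH} B. Green and A. J. Harper, \emph{Inverse questions for the large sieve}, Geom. Funct. Anal. 24 (2014), 1167--1203.
\bibitem{GS} B. Green and M. Sawhney, \emph{Primes of the form $p^2+nq^2$}, arXiv:2410.04189.
\bibitem{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012), 465--540.
\bibitem{Kai} W. Kai, \emph{Linear patterns of prime elements in number fields}, arXiv:2306.16983 (2026 version).
\bibitem{Kl} D. J. Kleitman, \emph{Families of non-disjoint subsets}, J. Combin. Theory 1 (1966), 153--155.
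\bibitem{OA} OpenAI, \emph{The additive indecomposability of the primes}, preprint, September 2026, github.com/openai/math.
\bibitem{STT} S. Suda, H. Tanaka and N. Tokushige, \emph{A semidefinite programming approach to a cross-intersection problem with measures}, arXiv:1504.00135.
\bibitem{TZ} T. Tao and T. Ziegler, \emph{Concatenation theorems for anti-Gowers-uniform functions and Host--Kra characteristic factors}, Discrete Anal. 2016:13.
\bibitem{TTV} L. Trevisan, M. Tulsiani and S. Vadhan, \emph{Regularity, boosting, and efficiently simulating every high-entropy distribution}, Proc. 24th IEEE Conference on Computational Complexity (2009), 126--136.
\end{thebibliography}

\end{document}
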